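# The continuum limit of quantum electrodynamics on the three-torus at all couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all Schwinger functions of non-compact lattice QED with Wilson fermions on a three-dimensional torus converge as the lattice spacing tends to zero. The charge, the fermion mass and the size of the torus are arbitrary, and the photon may be massless. No subsequence is taken and no mass counterterm is needed. We identify the limiting fermion propagator and show that the limiting theory is not free.

## 1. Introduction

### 1.1 Previous results

In [1] Dimock began a programme to construct QED₃ on a torus, that is, to control the lattice correlation functions as the spacing tends to zero. The strongest result I know is the outcome of that programme [2, 3, 4]. For positive fermion mass and sufficiently small charge, counterterms can be chosen so that the relative partition function is bounded above and below uniformly in the spacing. Bounds on correlation functions and the existence of the continuum limit are left open in [5].

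Continuum limits are known for QED₂ [6] and for scalar electrodynamics in two and three dimensions [7, 8]. See [9] for recent work on QED₂. Here we solve the ultraviolet problem of [1], without any smallness assumption. The infinite-volume limit is not treated.

### 1.2 The model

Rescaling the torus only changes the parameters, so we take $\mathbb T=(\mathbb R/\mathbb Z)^3$. Let $\varepsilon=1/N$ and $\Lambda=(\varepsilon\mathbb Z/\mathbb Z)^3$. Norms and inner products on $\Lambda$ carry the weight $\varepsilon^3$.

Momenta lie in $2\pi\mathbb Z^3$ modulo $2\pi N$ and are represented in $(-\pi N,\pi N]^3$. In this way lattice spinors form a subspace of $L^2(\mathbb T;\mathbb C^4)$. Lattice resolvents are extended by zero. Put $\hat k^2=4\varepsilon^{-2}\sum_\mu\sin^2(\varepsilon k_\mu/2)$.

Let $\gamma_\mu=\sigma_\mu\oplus(-\sigma_\mu)$, where the $\sigma_\mu$ are the Pauli matrices, and fix a Wilson parameter $w\in(0,1]$. For $b:\Lambda\to\mathbb C^3$ put $(U_\mu\psi)(x)=e^{i\varepsilon b_\mu(x)}\psi(x+\varepsilon e_\mu)$. The Wilson–Dirac operator is
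$$D(b)=\varepsilon^{-1}\sum_{\mu=1}^3\big(w+\Gamma_\mu^+U_\mu+\Gamma_\mu^-U_\mu^{-1}\big),\qquad \Gamma^\pm_\mu=\tfrac12(\pm\gamma_\mu-w).$$
For $w=1$ this is the operator of [4, 5].

Fix a charge $e>0$, a bare mass $m\in\mathbb R$ and a photon mass $m_\gamma\ge0$. Let $A$ be the centred Gaussian vector field with covariance $\delta_{\mu\nu}(\hat k^2+m_\gamma^2)^{-1}$. If $m_\gamma=0$, the mode $k=0$ is omitted. Let $\theta\in\mathbb R^3$ be a bounded random vector, independent of $A$, whose law does not depend on $\varepsilon$. The main cases are these.

- If $m_\gamma>0$ and $\theta=(\pi,\pi,\pi)$, we have the Feynman-gauge model with antiperiodic fermions, as in [1].
- If $m_\gamma=0$, the longitudinal part of $A$ is pure gauge, and we have the Maxwell action $\frac12\|dA\|^2$, as in [4]. Taking $\theta$ uniform on $[0,2\pi]^3$ integrates over flat connections.

Let $J$ be a smooth complex vector field. Let $F$ be a trace class operator on $L^2(\mathbb T;\mathbb C^4)$, compressed to the lattice subspace. After the Grassmann integration, the generating function is
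$$Z_\varepsilon(J,F)=\mathbb E\big[\exp\langle A,J\rangle\,\det(D(eA+\theta)+m+F)\big].$$
Take $J=\sum u_iJ_i$ and $F=\sum v_j|g_j\rangle\langle f_j|$, and differentiate $Z_\varepsilon(J,F)/Z_\varepsilon(0,0)$ at $u=v=0$. This gives the Schwinger functions $\langle\prod_iA(J_i)\prod_j\psi(f_j)\bar\psi(g_j)\rangle_\varepsilon$.

The lattice produces a finite mass shift $m_*$. With $W(k)=w\sum_\mu(1-\cos k_\mu)$, define
$$\kappa(k)=\frac{\sum_\mu\big[W(k)\big(w^2\sin^2\frac{k_\mu}2-\cos^2\frac{k_\mu}2\big)+w\sin^2k_\mu\big]}{W(k)^2+\sum_\mu\sin^2k_\mu},\qquad
m_*=e^2\int_{[-\pi,\pi]^3}\frac{\frac32w-\kappa(k)}{4\sum_\mu\sin^2\frac{k_\mu}2}\frac{d^3k}{(2\pi)^3}.$$
The function $\kappa$ is bounded, so the integral converges. In the single case $m_\gamma=0=m+m_*$ we assume $\mathbb P(\theta\notin2\pi\mathbb Z^3)>0$.

### 1.3 The result

**Theorem.** Let $e>0$, $m\in\mathbb R$ and $m_\gamma\geq0$ be arbitrary.

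**(a) Convergence.** There are constants $c_\varepsilon>0$, independent of $J$, $F$ and the law of $\theta$, such that
$$Z(J,F)=\lim_{\varepsilon\to0}c_\varepsilon^{-1}Z_\varepsilon(J,F)$$
exists and $Z(0,0)>0$. The convergence is locally uniform on every finite-dimensional complex space of sources. In particular, all Schwinger functions converge.

**(b) The limit.** There is a probability law $\mathsf P$ for $(A,\theta)$ with $Z(J,0)/Z(0,0)=\mathbb E_{\mathsf P}\exp\langle A,J\rangle$. Let $A^L$ be the Fourier truncation of $A$ to $|k|_\infty\le L$. If $m+m_*\ne0$, then
$$\mathsf S=\lim_{L\to\infty}\big(\gamma\cdot(\partial+ieA^L+i\theta)+m+m_*\big)^{-1}$$
exists in operator norm, in $\mathsf P$-probability, and
$$Z(J,F)/Z(0,0)=\mathbb E_{\mathsf P}\big[\exp\langle A,J\rangle\det(1+\mathsf SF)\big].$$

**(c) Non-triviality.** The law of $dA$ under $\mathsf P$ is singular with respect to its law in the free theory. If $m+m_*\neq0$, it is not Gaussian.

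Part (a) also gives convergence of correlations of the conserved current, tested against trigonometric polynomials without constant term. Indeed, such a source is a shift of $A$, and a Gaussian change of variables turns it into a change of $J$.

### 1.4 Method

We write the logarithm of the determinant as an integral over a mass scale $t$, and move its quadratic part into the Gaussian measure. Call the remainder at scale $t$ $R_t$. The main estimate is deterministic: for a typical field $a$ and **every** $h\in H^1$,
$$|R_t(a+h)-R_t(a)|\le Ct^{-1/4}(1+\|h\|_{H^1}^2).$$
Gaussian concentration then gives both summability over scales and exponential integrability. This replaces the large-field expansions of [1–4].

Several ideas come from elsewhere. Integrating out the fermions with regularised determinants follows Seiler [10]. Deducing integrability from bounds under Cameron–Martin shifts follows Friz and Oberhauser [11]. The factorisation in §3 is a form of the paracontrolled construction of the Anderson Hamiltonian [12]. Section 4 uses the Combes–Thomas argument, IMS localisation, and subdivision of cubes in the style of Birman, Solomyak and Rozenblum.

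## 2. Conventions and standard tools

Throughout, $n=10$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{(p)}$ for Schatten norms. We write $\nabla$ for the forward lattice gradient, and $\langle k\rangle=(1+|k|^2)^{1/2}$. The cube $jQ$ is the concentric dilate of the cube $Q$. Constants in $\lesssim$ never depend on $\varepsilon$, on the scale $t\ge 1$, or on the shift $h$. Put
$$s_t(b)=t(D(b)+t)^{-1},\qquad G_t=(D(0)+t)^{-1},\qquad B=B_t=(1+|k|^2/t^2)^{-1/6}.$$
The symbol of $D(0)$ is $\varepsilon^{-1}\big(i\sum_\mu\gamma_\mu\sin\varepsilon k_\mu+W(\varepsilon k)\big)$. Hence $\|G_t(k)\|\lesssim(t+|k|)^{-1}$.

**Properties of $D$.**

- For real $b$ we have $\operatorname{Re}D(b)\ge0$, so $\|s_t(b)\|\le1$. Also, $D(b)$ is the direct sum of an operator and its adjoint. So $\det(D(b)+m)\ge0$, and $\operatorname{Tr}s_t(b)^k$ is real.
- The transpose of $D(b)$ is conjugate to $D(-b)$ by $\sigma_2\oplus\sigma_2$. So $\operatorname{Tr}1_Qs_t(b)^n$ is even in $b$, also for complex $b$.
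- For any function $\phi$, $e^{i\phi}D(b)e^{-i\phi}=D(b-\nabla\phi)$.

**Localising a shift.** Let $Q$ be a cube with centre $x_Q$ and side between $10\varepsilon$ and $1/2$. Let $\bar h$ be the mean of $h$ on $Q$, and put $h^Q=1_Q(h-\bar h)$. Let $\phi=\bar h\cdot(x-x_Q)$ within distance $\varepsilon$ of $Q$, and $\phi=0$ elsewhere. The discrete Sobolev and Sobolev–Poincaré inequalities give
$$h-\nabla\phi=h^Q\text{ on }Q,\qquad\|h^Q\|_6\lesssim\|\nabla h\|_{L^2(Q)},\qquad\|\phi\|_\infty\lesssim\|h\|_{H^1}.\tag{1}$$

**Trace ideals** [13, Chapters 4 and 9]. For $p\ge2$ we have $\|f(x)g(k)\|_{(p)}\lesssim\|f\|_p\|g\|_{\ell^p}$. This follows by interpolation between $p=2$ and $p=\infty$, on $\Lambda$ as on $\mathbb T$. Consequently
$$\|g_1(k)f(x)g_2(k)\|\lesssim\|g_1\|_{\ell^{2p}}\|f\|_p\|g_2\|_{\ell^{2p}}.\tag{2}$$
In particular, for $p>9/2$ and a cube $Q$ of side $\ell\ge\varepsilon$,
$$\|BfB\|\lesssim t^{3/p}\|f\|_p,\qquad\|1_QB\|_{(n)}^n\lesssim(t\ell)^3,\qquad \|B\|_{(n)}^n\lesssim t^3.\tag{3}$$
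The regularised determinant is $\det_n(1-K)=\det\big[(1-K)\exp\sum_{k=1}^{n-1}K^k/k\big]$. It is continuous in $\|K\|_{(n)}$, it vanishes exactly when $1-K$ is not invertible, and
$$|{\det}_n(1-K)|\le\exp\big(C\|K\|_{(n)}^n\big).\tag{4}$$

**Gaussian concentration** [14]. Let $x$ be a finite-dimensional Gaussian vector and $\mathcal A$ a closed set. Let $d$ denote distance in the Cameron–Martin norm. Then
$$\mathbb E\exp\big(d(x,\mathcal A)^2/4\big)\le1/\mathbb P(x\in\mathcal A).\tag{5}$$

## 3. The resolvent in a rough field

Sections 3–5 are deterministic. Let $\tau_\mu$ be translation by $\varepsilon e_\mu$, and put
$$H[u^+,u^-]=\sum_\mu\big(\Gamma^+_\mu u_\mu^+\tau_\mu+\Gamma_\mu^-\tau_\mu^{-1}u_\mu^-\big).$$
Then $D(b)-D(0)=H[u^+,u^-]$ with $u^\pm=(e^{\pm i\varepsilon b}-1)/\varepsilon$. For a real field $a$, let $V=H[ia,-ia]$ be the linear part.

For $M=1,2,4,\dots$, let $P_M$ project onto $M\le\langle k\rangle<2M$. Let $\pi_M$ project onto $\langle k\rangle\le M^{1/4}$. Split $V=V_\uparrow+V_\downarrow+V_0$, where
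$$V_\uparrow=\sum_MP_MVP_{<M},\qquad V_\downarrow=\sum_MP_{<M}VP_M,\qquad V_0=\sum_MP_MVP_M.$$
Then $V_\downarrow G_tV_\uparrow=\sum_MY_M^t$, with $Y^t_M=P_{<M}VP_MG_tVP_{<M}$. We measure the size of $a$ by
$$X(a)=\varepsilon^{1/2}\|a\|_{100}+\sup_MM^{-0.51}\|P_{\le M}VP_{\le M}\|+\sum_M\|\pi_MY_M^1\pi_M\|.$$

In §§3–5 we assume $X(a)\le X_0$ and $t\ge t_1$. Here $t_1$ is large, depending only on $X_0$ and $w$. Implicit constants may depend on $X_0$ and $w$.

**Lemma 1.** There is $c_0>0$ with the following property. Suppose $\|h\|_6\le c_0t^{1/2}$, and suppose that either

1. $z=1$ and $h$ is real, or
2. $t\le20/\varepsilon$, $z\in\mathbb C$, $|z|\le t^{0.45}$, and $h$ is complex.

Then $s_t(za+h)=BOB$ with $\|O\|\lesssim1$. Moreover $|e^{\pm i\varepsilon(za+h)}|\lesssim1$.

*Proof.* Write $G=G_t$ and $E=D(za+h)-D(0)-zV$. Multiplying out shows that
$$D(za+h)+t=(1+zV_\downarrow G)\,G^{-1}(1+zGV_\uparrow)+zV_0-z^2V_\downarrow GV_\uparrow+E.$$
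Define
$$\alpha=B^{-1}GV_\uparrow B,\quad\beta=BV_\downarrow GB^{-1},\quad g=tB^{-1}GB^{-1},\quad u=t^{-1}B(zV_0-z^2V_\downarrow GV_\uparrow+E)B.$$
We have $\|g\|\lesssim1$. So if $z\alpha$, $z\beta$ and $u$ are small, Neumann series give
$$s_t(za+h)=B(1+\tilde gu)^{-1}\tilde gB,\qquad\tilde g=(1+z\alpha)^{-1}g(1+z\beta)^{-1}.\tag{6}$$

We now check the smallness. With $X=X(a)$,
$$\|\alpha\|+\|\beta\|+t^{-1}\|BV_0B\|\lesssim X\sum_MM^{0.51}t^{-1}(1+M/t)^{-2/3}\lesssim Xt^{-0.49}.\tag{7}$$
Next,
$$\|Y_M^t\|\lesssim X^2M^{0.02},\qquad \|Y_M^t-Y_M^1\|\lesssim X^2M^{0.02}\min(1,t/M),$$
and $\|B(1-\pi_M)\|\lesssim\min(1,tM^{-1/4})^{1/3}$. Therefore
$$\|B(Y_M^t-\pi_MY^1_M\pi_M)B\|\lesssim X^2M^{0.02}\min(1,tM^{-1/4})^{1/3}.\tag{8}$$
Summing over $M$ gives $t^{-1}\|BV_\downarrow GV_\uparrow B\|\lesssim(X+X^2)t^{-0.92}$.

In case 2 we have $\varepsilon\|za\|_\infty\le|z|\varepsilon^{0.47}X\le1$ and $\varepsilon\|h\|_\infty\le\varepsilon^{1/2}\|h\|_6\le1$. This bounds the exponentials. In both cases the coefficient functions of $E$ are bounded pointwise by $C(\varepsilon|z|^2|a|^2+|h|)$. By (3) with $p=50$ and $p=6$,
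$$t^{-1}\|BEB\|\lesssim|z|^2X^2t^{-0.94}+c_0.$$
Since $|z|\le t^{0.45}$, all the required quantities are small when $c_0$ is small and $t_1$ is large. ∎

## 4. Locality and large shifts

**Lemma 2.** Let $t\le20/\varepsilon$, and let $Q$ have side $\ell$ with $\max(10\varepsilon,1/t)\le\ell\le1/10$. Let $b,b'$ be complex fields, and put $s=s_t(b)$, $s'=s_t(b')$. Suppose that $e^{\pm i\varepsilon b}$, $e^{\pm i\varepsilon b'}$, $\|s\|$ and $\|s'\|$ are all $O(1)$. Then
$$|\operatorname{Tr}1_Qs^n|\le\|1_{2Q}s\|_{(n)}^n+Ce^{-ct\ell}\|s\|^n_{(n)}.\tag{9}$$
If $b=b'$ on $4Q$, then
$$|\operatorname{Tr}1_Q(s^n-s'^n)|\lesssim e^{-ct\ell}\big(\|s\|_{(n)}^n+\|s'\|_{(n)}^n\big).\tag{10}$$

*Proof.* Let $\varphi=-c't\operatorname{dist}(\cdot,Q)$. Since $D=D(b)$ couples only nearest neighbours, $\|e^\varphi De^{-\varphi}-D\|\lesssim c't$. For small $c'$ it follows that $e^\varphi se^{-\varphi}$ equals $s$ times an operator of norm at most 2. Hence, if $\operatorname{dist}(Q,\Omega)\ge\ell/4$,
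$$\|1_Qs^i1_\Omega\|_{(n/i)}\lesssim e^{-ct\ell}\|s\|_{(n)}^i,\qquad1\le i\le n.\tag{11}$$
Now (9) follows from (11), Hölder's inequality and the identity
$$1_Qs^n=1_Qs(1_{2Q}s)^{n-1}+\sum_{i=1}^{n-1}1_Qs^i(1-1_{2Q})s(1_{2Q}s)^{n-1-i}.$$

For (10), take a cutoff $\chi$ that equals 1 on $2Q$, is supported in $3Q$, and has Lipschitz constant $O(1/\ell)$. The operator $\delta=t^{-1}[D,\chi]$ has norm $O(1)$ and is supported at distance at least $\ell/4$ from $Q$. Since $\chi D(b')=\chi D(b)$, we have $s\chi-\chi s'=-s\delta s'$. Thus
$$1_Q(s^n-s'^n)1_Q=-\sum_{i=1}^n1_Qs^i\delta\, s'^{\,n+1-i}1_Q,$$
and (11) applies again. ∎

The next lemma puts no restriction on the size of $h$. It is essential that the bound is only quadratic in $h$, with a small coefficient.

**Lemma 3.** Let $h$ be any real field, and let $Q$ have side $\ell\in[C/t,1/10]$, with $C$ a large constant. Then
$$\|1_{2Q}s_t(a+h)\|_{(n)}^n\lesssim(t\ell)^3+t^{-1}\|\nabla h\|^2_{L^2(4Q)},\qquad
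\|s_t(a+h)\|^n_{(n)}\lesssim t^3+t^{-1}\|\nabla h\|_2^2.$$

*Proof.* Write $D=D(a+h)$. Let $\mathcal N(\Omega,\lambda)$ be the largest dimension of a space of spinors supported in $\Omega$ on which $\|D\psi\|\le\lambda\|\psi\|$. By the spectral theorem, $\|D\psi\|>\lambda\|\psi\|$ for all nonzero $\psi$ in a subspace of $L^2(\Omega)$ of codimension $\mathcal N(\Omega,\lambda)$.

*Step 1: subadditivity.* For $\rho\le1/10$, choose cubes $Q_i$ of side $\rho$ whose doubles have bounded overlap, and functions $\chi_i$ supported in $Q_i$. We require that $\sum\chi_i^2=1$, and that $x\mapsto(\chi_i(x))_i\in\ell^2$ has Lipschitz constant $O(1/\rho)$. Commuting $D$ with $\chi_i$ gives
$$\Big(\sum_i\|D\chi_i\psi\|^2\Big)^{1/2}\le\|D\psi\|+C_1\rho^{-1}\|\psi\|.$$
Since $\sum\|\chi_i\psi\|^2=\|\psi\|^2$, counting codimensions yields
$$\mathcal N(\Omega,\lambda)\le\sum_{i:\,Q_i\cap\Omega\ne\emptyset}\mathcal N(Q_i,\lambda+C_1/\rho).\tag{12}$$

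For a cube $Q'$ of side $\rho\le\min(1/10,2C_1/t_1)$, put
$$\mathcal N(Q')=\mathcal N(Q',2C_1/\rho),\qquad\mathcal E(Q')=\rho\|\nabla h\|^2_{L^2(2Q')}.$$

*Step 2: $\mathcal N(Q')\lesssim(1+\mathcal E(Q'))^3$.* If $\rho\le10\varepsilon$, the cube contains boundedly many sites and there is nothing to prove. Otherwise a unitary gauge transformation replaces $h$ by $h^{2Q'}$ without changing $\mathcal N(Q')$.

Take $\lambda=C(1+\mathcal E(Q'))/\rho$ with $C$ large. By (1), case 1 of Lemma 1 applies at scale $\lambda$. So $\|D\psi\|\le\lambda\|\psi\|$ implies $\|B_\lambda^{-1}\psi\|\lesssim\|\psi\|$. At least half of $\|\psi\|^2$ is then carried by momenta $|k|\le C'\lambda$. Hence
$$\mathcal N(Q')\le2\operatorname{Tr}(1_{Q'}1_{|k|\le C'\lambda})\lesssim(\rho\lambda)^3.$$

*Step 3: $\mathcal N(Q')\le N_0(1+\mathcal E(Q'))$ for a constant $N_0$.* Apply (12) with cubes of side $\rho/j$, where $j\ge3$. The doubles of those cubes that meet $Q'$ lie in $2Q'$. So, for a geometric constant $C_2\geq2$,
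$$\mathcal N(Q')\le\sum_i\mathcal N(Q_i),\qquad\sum_i(1+\mathcal E(Q_i))\le C_2j^3+C_2\mathcal E(Q')/j.$$
Fix $j=2C_2$. The last expression is at most $\mathcal E(Q')$ whenever $\mathcal E(Q')\ge2C_2j^3$. By Step 2, we can choose $N_0$ so that the claim holds when $\mathcal E(Q')\le2C_2j^3$ or $\rho\le10\varepsilon$. The claim then follows for all cubes by induction on the side.

Using (12) once more, with $\rho=C_1/\lambda$, we obtain for $\lambda\ge t$
$$\mathcal N(3Q,\lambda)\lesssim(\lambda\ell)^3+\lambda^{-1}\|\nabla h\|^2_{L^2(4Q)},\qquad\mathcal N(\Lambda,\lambda)\lesssim\lambda^3+\lambda^{-1}\|\nabla h\|_2^2.$$

*Step 4: singular values.* Let $\chi$ be the cutoff from Lemma 2, with $0\le\chi\le1$, and let $s=s_t(a+h)$. Then $\|D\chi s\|\le Ct$. Let $\psi$ lie in the span of the left singular vectors of $\chi s$ with singular value at least $\eta$. Then $\psi$ is supported in $3Q$, and $\|D\psi\|\le(Ct/\eta)\|\psi\|$. Therefore
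$$\|\chi s\|^n_{(n)}\le n\int_0^1\eta^{n-1}\mathcal N(3Q,Ct/\eta)\,d\eta.$$
This proves the first bound. Taking $\chi=1$ proves the second. ∎

## 5. The shift estimate

Put $f_t(b)=\operatorname{Tr}s_t(b)^n-\operatorname{Tr}s_t(0)^n$. Let $\Pi_t(b)$ be the quadratic term of its Taylor series at $b=0$, and put $R_t=f_t-\Pi_t$. By translation invariance, for real $b$,
$$\Pi_t(b)=\sum_q\langle\hat b(q),\hat\Pi_t(q)\hat b(q)\rangle,$$
where the $\hat\Pi_t(q)=\overline{\hat\Pi_t(-q)}$ are Hermitian $3\times3$ matrices.

**Proposition 4.** For $X(a)\le X_0$, $t\ge t_1$ and every real $h$,
$$|R_t(a+h)-R_t(a)|\lesssim t^{-1/4}(1+\|h\|_{H^1}^2).\tag{13}$$
Moreover,
$$\|\hat\Pi_t(q)\|\lesssim\min(t^{-1/2}\langle q\rangle^2,\ t^2).\tag{14}$$

*Proof.* Write $r=\|h\|_{H^1}$.

**The case $t\le20/\varepsilon$.** Partition $\mathbb T$ into cubes $Q$ of side $\ell=1/\lceil t^{0.95}\rceil$. Define $f_Q,\Pi_Q,R_Q$ by inserting $1_Q$ in the traces. Call a quantity *negligible* if it is $O(t^3e^{-ct\ell}(1+r^2))$. Since $t\ell\asymp t^{0.05}$, negligible errors summed over all $Q$ are $O(t^{-1}(1+r^2))$.

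Fix $Q$, and put
$$h'=h^{4Q},\qquad x=t^{-0.45},\qquad y=y_Q=Ct^{-1/2}\|\nabla h\|_{L^2(4Q)}.$$
By (1) we can choose $C$ so that $\|h'\|_6\le c_0t^{1/2}y$. By Lemma 1, (3) and (9), the function $f_Q(za+\zeta h')$ is analytic and $O((t\ell)^3)$ for $|z|\le1/x$, $|\zeta|\le1/y$. It is also even. So its Taylor coefficients satisfy
$$|c_{ij}|\lesssim(t\ell)^3x^iy^j,\qquad c_{ij}=0\text{ if }i+j\text{ is odd}.\tag{15}$$

Next let $|\zeta|\le1/(1+r)$. Lemma 1 applies to both $\zeta(a+h)$ and $\zeta(a+h')$. By (1), these fields agree on $4Q$ after a gauge transformation $e^{i\zeta\phi}$, which is bounded and has bounded inverse. By (10) and Cauchy's estimate in $\zeta$,
$$\Pi_Q(a+h)-\Pi_Q(a+h')\quad\text{is negligible.}\tag{16}$$

We claim that, up to a negligible error,
$$|R_Q(a+h)-R_Q(a)|\lesssim(t\ell)^3(x^3y+y^2).\tag{17}$$

Suppose first that $y\le1/2$. By (1), (10) and Lemmas 1 and 3, the difference $f_Q(a+h)-f_Q(a+h')$ is negligible. By (16), we may therefore replace $h$ by $h'$. Now
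$$R_Q(a+h')-R_Q(a)=\sum_{j\ge1,\ i+j\ge4}c_{ij},$$
and (15) gives (17).

Suppose next that $y>1/2$. By (9) and Lemma 3, $|f_Q(a+h)|+|f_Q(a)|\lesssim(t\ell)^3y^2$, up to a negligible error. Also,
$$|\Pi_Q(a+h')-\Pi_Q(a)|=|c_{11}+c_{02}|\lesssim(t\ell)^3y^2.$$
Together with (16), this gives (17) again.

We have $\sum_Qy_Q^2\lesssim r^2/t$, and hence $\sum_Qy_Q\lesssim\ell^{-3/2}t^{-1/2}r$. So the sum of (17) over $Q$ is at most a constant times
$$t^{0.15}\big(t^{-1.35+1.425-0.5}\,r+t^{-1}r^2\big)=t^{-0.275}r+t^{-0.85}r^2.$$
This proves (13).

Taking $a=0$ in (15) and (16), and using homogeneity, gives $|\Pi_t(h)|\lesssim t^{-0.85}r^2$. Lemma 1, (3) and Cauchy's estimate give $|\Pi_t(h)|\lesssim t^2\|h\|_6^2$. Testing both bounds on real plane waves gives (14).

**The case $t>20/\varepsilon$.** Expand $(1+D/t)^{-n}$ in powers of $D$. Write $\operatorname{Tr}(\varepsilon D)^k$ as a sum over closed walks of $k$ steps, with pauses allowed. By evenness,
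$$f_t(b)=\sum_{k\ge1}\binom{-n}k(\varepsilon t)^{-k}\sum_\omega c(\omega)\sum_{x\in\Lambda}\big(\cos b(\omega+x)-1\big).$$
Here $\omega$ runs over such walks based at $0$, and $\sum_\omega|c(\omega)|\le4\cdot9^k$. The quantity $b(\omega)$ is $\varepsilon$ times the signed sum of $b$ along $\omega$. We have
$$\sum_xh(\omega+x)^2\lesssim k^4\varepsilon r^2,\qquad\sum_xa(\omega+x)^6\le k^6\varepsilon^3\|a\|_6^6\lesssim k^6.$$
For the first bound, if $\omega$ does not wind around the torus, pair each step with an opposite step and use $\|\nabla h\|_2\le r$. If $\omega$ winds, use $k\varepsilon\ge1$ and $\|h\|_2\le r$.

The function $\Psi(v)=\cos v-1+v^2/2$ satisfies $|\Psi(v+v')-\Psi(v)|\le|v|^3|v'|+v'^2$. By Cauchy–Schwarz,
$$|R_t(a+h)-R_t(a)|\lesssim(\varepsilon t)^{-1}(\varepsilon^{1/2}r+\varepsilon r^2)\lesssim t^{-1/2}(1+r^2).$$
Likewise $|\Pi_t(h)|+|R_t(h)|\lesssim t^{-1}r^2$. Since $\langle q\rangle\lesssim t$ in this case, (14) follows. ∎

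## 6. The reference Gaussian measure

Let $T\ge2|m|+2|m_*|$ be large. On $[T,\infty)$ put $d\varpi(t)=(1-m/t)^{n-1}dt/t$, and let $\Pi=\int\Pi_t\,d\varpi$. By (14), which does not involve $a$,
$$\|\hat\Pi(q)\|\lesssim\min(T^{-1/2}\langle q\rangle^2,\ \langle q\rangle^{8/5}).$$

Let $C^0(q)=e^2(\hat q^2+m_\gamma^2)^{-1}$ be the covariance of $a=eA$, with $C^0(0)=0$ if $m_\gamma=0$. Multiply the law of $a$ by $e^{-\Pi(a)}$ and normalise. For large $T$ the result is a Gaussian law with covariance $C=C^0(1+2C^0\hat\Pi)^{-1}$, and
$$\|C(q)-C^0(q)\|\lesssim\min(T^{-1/2},\langle q\rangle^{-2/5})\,C^0(q).\tag{18}$$
From now on $a$ has this law. We write $\mathbb E_T$ for expectation over $a$ and the independent vector $\theta$. In this section, implicit constants do not depend on $T$.

For $M\geq2$, define the scalars
$$\varsigma_M=e^2\varepsilon\sum_{M\le\langle k\rangle<2M}\kappa(\varepsilon k)/\hat k^2,$$
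where the sum is over lattice momenta. Put $\varsigma_1=0$. Then $|\varsigma_M|\lesssim\varepsilon M$, and $\varsigma_M=0$ unless $M\lesssim1/\varepsilon$.

**Lemma 5.** We have $\mathbb E_TX(a)\lesssim1$. More precisely,
$$\mathbb E_T\|P_{\le M}VP_{\le M}\|\lesssim M^{0.505},\qquad\mathbb E_T\|\pi_M(Y_M^1-\varsigma_M)\pi_M\|\lesssim M^{-2/5}.\tag{19}$$

*Proof.* Since $\|C(q)\|\lesssim\langle q\rangle^{-2}$, the pointwise variance of $a$ is $O(1/\varepsilon)$. This bounds the first term of $X$.

Only the modes $|q|\le4M$ of $a$ enter $P_{\le M}VP_{\le M}$. Their sum has pointwise variance $O(M)$. So (2) with $p=600$ gives the first bound in (19).

The Fourier matrix of $V$ is
$$V(k,p)=\sum_\mu\hat a_\mu(k-p)v_\mu(k,p),\qquad v_\mu(k,p)=i\big(\Gamma^+_\mu e^{i\varepsilon p_\mu}-\Gamma_\mu^-e^{-i\varepsilon k_\mu}\big).$$
For $M\geq2$ and $\langle p\rangle,\langle p'\rangle\le M^{1/4}$,
$$Y_M^1(p,p')=\sum_{M\le\langle k\rangle<2M}\ \sum_{\mu,\nu}\hat a_\mu(p-k)\hat a_\nu(k-p')\,v_\mu(p,k)G_1(k)v_\nu(k,p').$$
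By Wick's rule, the variance of each entry is a sum of $O(M^3)$ terms of size $O(M^{-6})$. There are $O(M^{3/2})$ entries. So the centred part of $\pi_MY_M^1\pi_M$ has expected Hilbert–Schmidt norm $O(M^{-3/4})$.

The mean vanishes unless $p=p'$. In that case it is a sum of $O(M^3)$ terms of size $O(M^{-3})$. Replacing $C$ by $C^0$ costs $O(M^{-2/5})$, by (18). Then replacing $p$ and $m_\gamma$ by $0$, and $G_1(k)$ by $D(0)(k)^{-1}$, costs $O(M^{-3/4})$. What remains is
$$e^2\varepsilon\sum_{k,\mu}\frac{(i\gamma_\mu c_\mu+wd_\mu)\big(W(\varepsilon k)-i\gamma\cdot\sin\varepsilon k\big)(i\gamma_\mu c_\mu+wd_\mu)}{\hat k^2\big(W(\varepsilon k)^2+\sum_\nu\sin^2\varepsilon k_\nu\big)},$$
where $c_\mu=\cos(\varepsilon k_\mu/2)$ and $d_\mu=\sin(\varepsilon k_\mu/2)$. The terms with an odd number of $\gamma$'s are odd in $k$ and cancel. The other terms sum to $\varsigma_M$. This proves (19). Finally, $\sum_M|\varsigma_M|\lesssim1$. ∎

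Fix $X_0$, independent of $\varepsilon$ and $T$, such that $\mathbb P(X(a)\le X_0)\ge3/4$. Then require $T\ge t_1$.

**Lemma 6.** There is $c>0$, independent of $\varepsilon$, $T$, $t$ and the law of $\theta$, such that for $t\ge T$
$$\mathbb E_T\exp\big(ct^{1/4}|R_t(a+\theta)-\mathbb E_TR_t(a)|\big)\lesssim1,\qquad
\sup_\varepsilon\mathbb E_T\exp\big(ct\|s_t(a+\theta)\|^n_{(n)}\big)<\infty.\tag{20}$$

*Proof.* The Cameron–Martin norm dominates a fixed multiple of $\|h\|_{H^1}$. Let $\bar R$ be a median of $R_t(a)$. Each of the sets
$$\mathcal A_\pm=\{X\le X_0,\ \pm(R_t-\bar R)\le0\}$$
has probability at least $1/4$. Let $d_\pm$ be the Cameron–Martin distance from $a$ to $\mathcal A_\pm$. Apply (13) and Lemma 3 with base points in $\mathcal A_\pm$. This gives
$$|R_t(a+\theta)-\bar R|\lesssim t^{-1/4}(1+|\theta|^2+d_+^2+d_-^2),\qquad\|s_t(a+\theta)\|_{(n)}^n\lesssim t^3+t^{-1}d_+^2.$$
Now use (5). The case $\theta=0$ shows that $|\bar R-\mathbb E_TR_t(a)|\lesssim t^{-1/4}$. ∎

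## 7. Convergence of resolvents

We use the following consequence of (2), at fixed $t$.

**(∗)** Suppose that $u^\pm_\varepsilon$ are bounded in $L^6(\Lambda)$, and that their Fourier coefficients converge to those of functions $u^\pm$. Then $BH[u^+_\varepsilon,u^-_\varepsilon]B$ converges in norm to $B\sum_\mu(\Gamma_\mu^+u_\mu^++\Gamma_\mu^-u_\mu^-)B$.

Indeed, the matrix entries converge, and the high-momentum parts are uniformly small because $B\in\ell^{12}$. The same statement holds with boundedness and convergence in probability.

Take $a=0$ in (6), and take $h$ to be a small complex multiple of a trigonometric polynomial. The multiplier $g$ converges in norm as $\varepsilon\to0$. By (∗), so does $u$. Hence $s_t(h)\to t(\gamma\cdot(\partial+ih)+t)^{-1}$ in $\|\cdot\|_{(n)}$. By Cauchy's formula, $\hat\Pi_t(q)$ converges to its continuum counterpart. By (14) and dominated convergence, $\hat\Pi(q)$ and $C(q)$ converge too.

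Realise all the fields $a_\varepsilon$ as linear functions of one white noise $\xi$, so that $\hat a_\varepsilon(q)=C_\varepsilon(q)^{1/2}\hat\xi(q)$ for $|q|_\infty<\pi N$. Each Fourier coefficient then converges to that of a continuum Gaussian field $a$, which satisfies (18). Let $a^L$ be its truncation to $|q|_\infty\le L$. For a real trigonometric polynomial $b$, put
$$\mathcal D(b)=\gamma\cdot(\partial+ib)+m_*,\qquad s_t[b]=t(\mathcal D(b)+t)^{-1}.$$

**Lemma 7.** For each $t\ge T$, the operators $s_t(a_\varepsilon+\theta)$, as $\varepsilon\to0$, and $s_t[a^L+\theta]$, as $L\to\infty$, converge in probability in $\|\cdot\|_{(n)}$ to the same limit $\mathsf s_t$.

*Proof.* We first show that $\alpha$, $\beta$ and $u$, with $z=1$ and $h=\theta$, converge in norm, in probability.

*Lattice fields.* For fixed $M$, each block in (7), (8) and (19) converges. Its limit is the block built from $V=i\gamma\cdot a$ and $G_t=(\gamma\cdot\partial+t)^{-1}$, with $\varsigma_M=0$. The bounds (7), (8) and (19) are summable in $M$ uniformly in $\varepsilon$, and $X(a_\varepsilon)$ is bounded in probability. So the corresponding series converge.

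Two terms of $u$ remain. Put $d\mu(k)=(2\pi)^{-3}\big(4\sum_\nu\sin^2\frac{k_\nu}2\big)^{-1}d^3k$ on $[-\pi,\pi]^3$. Each $\varsigma_M$ tends to $0$, the sum $\sum|\varsigma_M|$ is bounded, and $\sum\varsigma_M$ is a Riemann sum for $e^2\int\kappa\,d\mu$. Since $B\pi_MB\to B^2$ as $M\to\infty$,
$$\sum_M\varsigma_MB\pi_MB\to\Big(e^2\int\kappa\,d\mu\Big)B^2.$$

The coefficients of $E$ are $\pm i\theta_\nu-\frac12\varepsilon a_{\varepsilon,\nu}^2$, plus terms that tend to $0$ in $L^6$ in probability. The function $\varepsilon a_{\varepsilon,\nu}^2$ is bounded in $L^6$ in probability. By (18), its mean tends to $e^2\int d\mu$. Each of its Fourier coefficients has variance $O(\varepsilon^2\sum_q\langle q\rangle^{-4})$. So (∗) gives
$$BEB\to B\Big(i\gamma\cdot\theta+\tfrac32we^2\int d\mu\Big)B.$$
Together, these two terms contribute $t^{-1}B(i\gamma\cdot\theta+m_*)B$ to the limit of $u$.

*Truncated fields.* Now take $V=i\gamma\cdot a^L$ and $E=i\gamma\cdot\theta+m_*$, and omit the first term of $X$. Formula (6) still holds, as one checks on the dense set of vectors $(\mathcal D+t)\psi$ with $\psi$ a trigonometric polynomial. The bounds (7) and (8) are unchanged.

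The proof of (19) also applies, uniformly in $L$, with $\varsigma_M=0$. Indeed, replacing $1_{|k-p|_\infty\le L}$ by $1_{|k|_\infty\le L}$ changes only $O(\langle p\rangle M^2)$ terms, and the final summand is odd in $k$. So $\alpha,\beta,u$ have the same limits as on the lattice.

*Conclusion.* Given $\delta>0$, choose $t'\ge t$ so large that, for each member of either family, the smallness conditions for (6) hold at $t'$ with probability at least $1-\delta$. Under those conditions, (6) is a Lipschitz function of $(\alpha,\beta,g,u)$ with values in the Schatten class of order $n$.

For $S_t=s_t/t$ we have
$$S_t=\sum_{j\ge0}(t'-t)^jS_{t'}^{\,j+1},\qquad\|(t'-t)S_{t'}\|\le\frac{t'-t}{t'-|m_*|}<1.\tag{21}$$
So $S_t$ is a Lipschitz function of $S_{t'}$ in $\|\cdot\|_{(n)}$. Since $\delta$ is arbitrary, the two families are jointly Cauchy in probability. ∎

## 8. Proof of parts (a) and (b)

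**A formula for the determinant.** For real $b$ and $D=D(b)$, put
$$\Phi_t(b)=\log\det(D+t)-\sum_{k=1}^{n-1}\frac{(t-m)^k}k\operatorname{Tr}(D+t)^{-k}.$$
The derivative telescopes:
$$\partial_t\Phi_t=(t-m)^{n-1}\operatorname{Tr}(D+t)^{-n}.$$
At fixed $\varepsilon$, $\Phi_t(b)-\Phi_t(0)\to0$ as $t\to\infty$. Hence $\Phi_T(b)-\Phi_T(0)=-\int f_t(b)\,d\varpi$.

Put $K_F=(D+T)^{-1}(T-m-F)$, so that $D+m+F=(D+T)(1-K_F)$. Then
$$\det(D+m+F)=e^{\Phi_T(b)}\Delta(F),\qquad\Delta(F)={\det}_n(1-K_F)\exp\sum_{k=1}^{n-1}\frac1k\operatorname{Tr}(K_0^k-K_F^k).$$
Take $b=a_\varepsilon+\theta$ and absorb $e^{-\Pi(a_\varepsilon)}$ into the Gaussian law. We obtain
$$Z_\varepsilon(J,F)=c_\varepsilon\,\mathbb E_T\big[\exp(\langle a_\varepsilon,J\rangle/e)\,\Delta_\varepsilon(F)\exp(-\mathcal V_\varepsilon)\big],\tag{22}$$
$$\mathcal V_\varepsilon=\int\big(R_t(a_\varepsilon+\theta)-\mathbb E_TR_t(a_\varepsilon)\big)d\varpi+\Pi(a_\varepsilon+\theta)-\Pi(a_\varepsilon).$$
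The constant $c_\varepsilon$ does not depend on $J$, $F$ or $\theta$. It is finite and positive because, at fixed $\varepsilon$, $\mathbb E_TR_t=O(1/t)$ by the end of §5.

**Uniform integrability.** The term $\Pi(a_\varepsilon+\theta)-\Pi(a_\varepsilon)$ is affine in $\hat a_\varepsilon(0)$, with bounded convergent coefficients. So it converges, and all its exponential moments are bounded.

We have $\int t^{-1/4}d\varpi\lesssim T^{-1/4}$. So Jensen's inequality and (20) bound $\mathbb E_T\exp(p|\mathcal V_\varepsilon|)$, uniformly in $\varepsilon$, for $p\le c'T^{1/4}$.

By (4), $|\Delta_\varepsilon(F)|\le C_F\exp\big(C\|s_T(a_\varepsilon+\theta)\|^n_{(n)}\big)$. Here $C$ does not depend on $T$, and $C_F$ depends only on $\|F\|_{(1)}$. Using (20) again, for any $p<\infty$ and all sufficiently large $T$,
$$\sup_\varepsilon\mathbb E_T\big[|\Delta_\varepsilon(F)|^p+\exp(p|\mathcal V_\varepsilon|)\big]<\infty.\tag{23}$$
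Fix $T$ so that this holds with $p=6$.

**Convergence.** By Lemma 7, $\Delta_\varepsilon(F)$ converges in probability to the same expression $\Delta(F)$ built from $\mathsf s_T$.

Fix $t\geq T$. By Lemma 7 and (20), $f_t(a_\varepsilon+\theta)$ and $f_t(a_\varepsilon)$ converge in $L^1$. Also, $\Pi_t(a_\varepsilon+\theta)-\mathbb E_T\Pi_t(a_\varepsilon)$ converges in $L^2$. Indeed, it converges mode by mode, and by (14) the modes $|q|>L$ contribute variance $O\big(t^4\sum_{|q|>L}\langle q\rangle^{-4}\big)$.

So the integrand in $\mathcal V_\varepsilon$ converges in $L^1$ for each $t$. By (20), its $L^1$ norm is $O(t^{-1/4})$. By dominated convergence, $\mathcal V_\varepsilon$ converges in $L^1$ to a limit $\mathcal V$.

With (23), this shows that $c_\varepsilon^{-1}Z_\varepsilon(J,F)$ converges to
$$Z(J,F)=\mathbb E_T\big[\exp(\langle a,J\rangle/e)\,\Delta(F)\exp(-\mathcal V)\big].$$
On any finite-dimensional space of sources, the functions $c_\varepsilon^{-1}Z_\varepsilon$ are entire and locally uniformly bounded. By Vitali's theorem they converge locally uniformly, with all derivatives.

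**Positivity.** We know that $\Delta(0)\ge0$ and that $\mathcal V$ is finite almost surely. It remains to show that $\Delta(0)\ne0$ with positive probability.

Choose $\theta_0$ in the support of $\theta+\hat a(0)$ such that $\mathcal D(\theta_0)+m$ is invertible. Any point of the support works if $m+m_*\ne0$. Otherwise take $\theta_0\notin2\pi\mathbb Z^3$. This is possible because $\hat a(0)$ is nondegenerate when $m_\gamma>0$, and by our assumption on $\theta$ when $m_\gamma=0$.

By continuity of $\det_n$, there is $\delta>0$ such that $\Delta(0)\ne0$ whenever $\|\mathsf s_T-s_T[\theta_0]\|_{(n)}\le2\delta$. By the resolvent identity, there is $\delta'>0$ such that $\|b-\theta_0\|_\infty<\delta'$ implies $\|s_T[b]-s_T[\theta_0]\|_{(n)}\le\delta$.

For $L'>L$ put $a'=a^{L'}-a^L$. As in Lemma 7, the bounds (19) hold for $a'$ with $\varsigma_M=0$. The blocks with $M<L/4$ vanish. So $\mathbb E_TX(a')\to0$ as $L\to\infty$, uniformly in $L'$.

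Use (6)–(8) at a fixed large scale, with $h=b$, and then use (21). This shows that, if $X(a')$ is small enough,
$$\|s_T[b+a']-s_T[b]\|_{(n)}\le\delta\quad\text{whenever }\|b-\theta_0\|_\infty<\delta'.$$
Fix $L$ so that $X(a')$ is this small with probability at least $1/2$, for every $L'$.

The event $\|a^L+\theta-\theta_0\|_\infty<\delta'$ involves only $\theta$ and finitely many Gaussian modes. It has positive probability $p_0$ and is independent of $a'$. Hence $\|s_T[a^{L'}+\theta]-s_T[\theta_0]\|_{(n)}\le2\delta$ with probability at least $p_0/2$. Letting $L'\to\infty$ gives $Z(0,0)>0$. This proves (a).

**Identification.** Define $\mathsf P$ by the density
$$\varrho=\Delta(0)\exp(-\mathcal V)/Z(0,0)$$
with respect to the reference law of $(A,\theta)=(a/e,\theta)$. Suppose $m+m_*\ne0$. The operators
$$\big(1-(T-m)(\mathcal D(b)+T)^{-1}\big)^{-1}=1+(T-m)(\mathcal D(b)+m)^{-1}$$
are bounded uniformly in real $b$, because $\mathcal D(b)-m_*$ is skew-adjoint. So the limiting operator $1-K_0$ is invertible, and by Lemma 7
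$$(\mathcal D(a^L+\theta)+m)^{-1}\to\mathsf S=(1-K_0)^{-1}\mathsf s_T/T.$$
The identity $\Delta(F)=\Delta(0)\det\big(1+(1-K_0)^{-1}(K_0-K_F)\big)$ holds for finite rank operators, and hence in general by continuity. It reads $\Delta(F)=\Delta(0)\det(1+\mathsf SF)$. This proves (b). ∎

## 9. Proof of part (c)

**The polarisation at large momentum.** In the continuum, each entry of $\hat\Pi_t(q)$ is a fixed linear combination of the sums
$$t^n\sum_{k\in2\pi\mathbb Z^3}\operatorname{tr}\big[G_t(k)^i\gamma_\mu G_t(k+q)^j\gamma_\nu\big],\qquad i+j=n+2.$$
By Hölder's inequality, the fourth $k$-derivatives of the summand, including the factor $t^n$, have $L^1(\mathbb R^3)$ norm $O(t^{-3})$, uniformly in $q$. By Poisson summation, replacing the sum by $\int d^3k/(2\pi)^3$ costs $O(t^{-3})$.

The integral is given by the standard one-loop vacuum polarisation; see [15], whose parity-even part we double for four-component spinors. Let $P^\perp$ project onto $q^\perp$. On $\mathbb R^3$, the quadratic term of $\log\det(\gamma\cdot(\partial+ih)+t)$ has symbol $-\frac12\mathsf p(t,q)P^\perp$, where
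$$\mathsf p(t,q)=|q|\,\varphi(t/|q|),\qquad\varphi(v)=\frac1{4\pi}\big[2v+(1-4v^2)\operatorname{arccot}2v\big].$$
We use only the $n$-th $t$-derivative of this formula, which is an absolutely convergent integral and needs no regularisation. It gives
$$\hat\Pi_t(q)=\frac{(-t)^n}{2(n-1)!}\,\partial_t^n\mathsf p(t,q)\,P^\perp+O(t^{-3}).$$
Integrate against $d\varpi$, by parts. The function $\varphi$ is smooth up to $v=0$, and $\varphi(0)=1/8$. So, at fixed $T$,
$$\hat\Pi(q)=\frac12\sum_{k=0}^{n-1}\frac{(m-T)^k}{k!}\partial_t^k\mathsf p(T,q)\,P^\perp+O(1)=\frac{|q|}{16}P^\perp+O(1).$$

**Singularity.** For each pair $\pm q\ne0$, choose a real unit vector $v_q\perp q$. The variables $v_q\cdot\hat a(q)$ are functions of $dA$. They are independent Gaussians under both the free law and the reference law. The ratio of their variances under the two laws is
$$1-\frac{e^2}{8|q|}+O(|q|^{-2}).$$
Since $\sum_{q\neq0}|q|^{-2}=\infty$, Kakutani's theorem shows that the two laws of $dA$ are mutually singular. The law $\mathsf P$ is absolutely continuous with respect to the reference law. This proves the first claim of (c).

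**Non-Gaussianity.** Let $m+m_*\ne0$. The operator $(T-m)(\mathcal D(b)+T)^{-1}$ is normal. Its eigenvalues have the form $x=(T-m)/(i\lambda+T+m_*)$ with $\lambda$ real. They satisfy $|x|\le3$ and $|1-x|\ge c/T$. Treating $|x|\le1/2$ and $|x|>1/2$ separately gives
$$\log\Big|(1-x)\exp\sum_{k=1}^{n-1}x^k/k\Big|\ge-C(\log T)|x|^n.$$
Passing to the limit, we get $\Delta(0)\ge\exp\big(-C\log T\,\|\mathsf s_T\|^n_{(n)}\big)$. Since $T/\log T\to\infty$, (20), (23) and Fatou's lemma give the following. For any $p<\infty$ and all sufficiently large $T$, both $\varrho$ and $1/\varrho$ lie in $L^p$ of the reference law.

Let $J$ be a real trigonometric polynomial without constant term, and put $\eta=\langle A,J\rangle$. Let $v_T$ be the variance of $\eta$ under the reference law, and $v_0$ its variance under the free law. Hölder's inequality, used in both directions, gives for real $\lambda$
$$c\exp\Big(\frac p{p+1}\frac{\lambda^2v_T}2\Big)\le\mathbb E_{\mathsf P}\exp(\lambda\eta)\le C\exp\Big(\frac p{p-1}\frac{\lambda^2v_T}2\Big),$$
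with $c,C>0$ independent of $\lambda$.

The middle term is a limit of normalised lattice expectations, so it does not depend on $T$. By (18), $v_T\to v_0$ as $T\to\infty$, and $p$ can then be taken arbitrarily large. Therefore
$$\lim_{\lambda\to\infty}\lambda^{-2}\log\mathbb E_{\mathsf P}\exp(\lambda\eta)=v_0/2.$$
Also $\mathbb E_{\mathsf P}\eta=0$, by lattice translation invariance. If $dA$ were Gaussian under $\mathsf P$, it would therefore have the free mean and the free covariance, and hence the free law. This contradicts the singularity proved above. ∎

## References

1. J. Dimock, *Quantum electrodynamics on the 3-torus I: First step*, arXiv:math-ph/0210020.
2. J. Dimock, *Ultraviolet regularity for QED in d=3*, arXiv:1512.04373.
3. J. Dimock, *Multiscale block averaging for QED in d=3*, arXiv:1712.10029.
4. J. Dimock, *Ultraviolet stability for QED in d=3*, arXiv:2009.01156.
5. J. Dimock, *Stability for QED in d=3: an overview*, J. Math. Phys. 63 (2022), 042305.
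6. D. Weingarten and J. Challifour, *Continuum limit of QED₂ on a lattice*, Ann. Phys. 123 (1979); D. Weingarten, part II, Ann. Phys. 126 (1980).
7. D. Brydges, J. Fröhlich and E. Seiler, *On the construction of quantized gauge fields* I–III, Ann. Phys. 121 (1979); Commun. Math. Phys. 71 (1980) and 79 (1981).
8. C. King, *The U(1) Higgs model* I, II, Commun. Math. Phys. 102 and 103 (1986). This builds on T. Balaban, *(Higgs)₂,₃ quantum fields in a finite volume* I–III, Commun. Math. Phys. 85, 86 (1982) and 88 (1983).
9. *Non-perturbative renormalization for lattice massive QED₂: the ultraviolet problem*, arXiv:2602.03705.
10. E. Seiler, *Schwinger functions for the Yukawa model in two dimensions with space-time cutoff*, Commun. Math. Phys. 42 (1975).
11. P. Friz and H. Oberhauser, *A generalized Fernique theorem and applications*, arXiv:1004.1923.
12. M. Gubinelli, P. Imkeller and N. Perkowski, *Paracontrolled distributions and singular PDEs*, Forum Math. Pi 3 (2015); R. Allez and K. Chouk, *The continuous Anderson hamiltonian in dimension two*, arXiv:1511.02718.
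13. B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.
14. B. Maurey, *Some deviation inequalities*, Geom. Funct. Anal. 1 (1991).
15. S. Deser, R. Jackiw and S. Templeton, *Topologically massive gauge theories*, Ann. Phys. 140 (1982).
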